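\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}
\newcommand{\1}{\mathbf{1}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\IP}[1]{\langle #1\rangle}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}{Lemma}[section]
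\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\title[Moments below the convexity barrier]{Moments of Rankin--Selberg $L$-functions below the convexity barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_0$ be a tempered cuspidal representation of $\GL_m$ over $\Q$ of conductor $1$. We evaluate the shifted $2k$-th moment of $L(\frac12,\pi\times\pi_0)$ over the cuspidal representations $\pi$ of $\GL_n$ of large prime conductor, with a short average along the critical line, whenever $km<2n$. The main term is the one conjectured by Conrey, Farmer, Keating, Rubinstein and Snaith, and the error term saves a power. This covers every such moment strictly below the convexity barrier. Special cases are the $(4n-2)$-th moment of standard $L$-functions, the fourth moment for $\GL_n\times\GL_{n-1}$ and the second moment for $\GL_n\times\GL_{2n-1}$. The main input is a count of short vectors in lattices weighted by the squared magnitude of a Poincar\'e series.
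\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Fix a cuspidal representation $\pi_0$ of $\GL_m$ over $\Q$. Let $\pi$ vary over the cuspidal representations of $\GL_n$ of prime conductor $q$, with arbitrary central character and bounded archimedean parameters. We are interested in the average of $|L(\frac12,\pi\times\pi_0)|^{2k}$. Its leading term was predicted by Keating--Snaith \cite{KS}, and its full main term in \cite{CFKRS}; see also \cite{DGH}.

The family has about $q^n$ members, while the convexity bound for a single term is $q^{km/2+\epsilon}$. So any proof of these conjectures for $km>2n$ would imply subconvexity in the prime level aspect, which is open for $n\ge3$. We call $km=2n$ the \emph{convexity barrier}. The natural problem is to evaluate all the moments below it.

In higher rank the methods in the literature stop halfway. Using Rankin--Selberg periods, Jana \cite{Ja} obtained an asymptotic formula for the second moment on $\GL_n\times\GL_n$ in an archimedean conductor aspect. Dobrowolski--Jana--Nunes \cite{DJN} did so in the level aspect, with an error term of nearly square-root strength. Relative trace formul\ae\ give the second moment on $\GL_n\times\GL_{n-1}$ \cite{JN2,Ya}. All of these have $km\le n$. It is suggested in \cite{Ja} that an additional average over the center should reach the $(2n+2)$-th moment of standard $L$-functions.

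More is known in low rank. For $n=2$, Chandee--Li evaluated the sixth moment for holomorphic forms on $\Gamma_1(q)$, with a short $t$-average and a power saving \cite{CL1}, and they bounded the eighth \cite{CL2}. For Dirichlet $L$-functions averaged over the modulus and over $t$, the sixth moment is due to Conrey--Iwaniec--Soundararajan \cite{CIS} and the eighth to Chandee--Li--Matom\"aki--Radziwi\l\l\ \cite{CLMR}. These proofs extract off-diagonal main terms from congruences or Kloosterman sums, and then match them with the conjecture by a computation.

In this paper we treat the whole range $km<2n$ in every rank. We estimate no Kloosterman sum and compute no off-diagonal main term.

\subsection{Main theorems}

Throughout, $\pi_0$ is a fixed unitary cuspidal representation of $\GL_m(\A)$ that is unramified at every prime and tempered at every place. Examples are the trivial character and the symmetric powers of holomorphic eigenforms of level one \cite{NT}.

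For $u\in\R^k$ we define in \eqref{eq:S} a Dirichlet polynomial $S_u(\pi)$. It is a $k\times k$ determinant whose $i$-th row consists of smooth pieces, of length $e^{u_i}$, of the Dirichlet series of $L(\frac12,\pi\times\pi_0)$. Its coefficients define a Poincar\'e series $F_{f_u}$ for the mirabolic subgroup $P_n$; see \S\ref{sec:poincare}. Each $g\in\GL_n(\A)$ determines a lattice $\Lambda_g\subset\R^n$.

\begin{thmA}\label{thm:A}
Let $n\ge1$ and $k\ge0$. Suppose that $Q\ge1$, $Q^{m/2}\le Y\le Q^m$, and $e^{u_i}\le Y$ for all $i$. Then
\[
\int_{P_n(\Q)\bs\GL_n(\A)}|F_{f_u}(g)|^2\,\#\{v\in\Lambda_g:|v|\le1/Q\}\,dg\ll_\epsilon Q^\epsilon\Bigl(1+\frac{Y^k}{Q^n}\Bigr).
\]
\end{thmA}

When $e^{u_i}=Y$ for all $i$, the lattices that occur have covolume $\asymp Y^{-k}$. So the bound is the one suggested by comparing volumes.

We now describe the family. Let $\fF(q)$ be the set of unitary cuspidal representations of $\GL_n(\A)$ of conductor $q$. It is stable under twisting by $|\det|^{it}$. Let $d\nu$ be the harmonic measure of \S\ref{sec:poincare}. On $\fF(q)$ it is a sum over twist classes together with an integral over $t$, with weight $\asymp1/\Res_{s=1}L(s,\pi\times\tilde\pi)$.

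Let $h\ge0$ be any of the archimedean weights defined in \S\ref{sec:choices}. It is supported on the spherical $\pi_\infty$ and decays rapidly in the Langlands parameter $\mu\in\C^n$. Its product $dm_h$ with the Plancherel measure has mass $1$. We write
\[
\E_q[\Psi]=\frac1{q^n-1}\int_{\fF(q)}\Psi(\pi)\,h(\pi_\infty)\,d\nu(\pi).
\]
For $\pi\in\fF(q)$ with $\pi_\infty$ spherical, the functional equation reads
\begin{equation}\label{eq:FE}
L(\tfrac12+z,\pi\times\pi_0)=\varepsilon_\pi X_q(z,\mu)\,L(\tfrac12-z,\tilde\pi\times\tilde\pi_0),
\end{equation}
where
\[
X_q(z,\mu)=q^{-mz}\prod_{a=1}^n\frac{L_\infty(\frac12-z-\mu_a,\tilde\pi_0)}{L_\infty(\frac12+z+\mu_a,\pi_0)}.
\]
Let $A_p$ be the Satake matrix of $\pi_0$ at $p$. For $z,z'\in\C^k$ put
\[
Z(z,z')=\prod_p\int_{\mathrm U(n)}\prod_{i=1}^k\det\bigl(1-p^{-\frac12-z_i}A_p\otimes g\bigr)^{-1}\det\bigl(1-p^{-\frac12+z_i'}\bar A_p\otimes\bar g\bigr)^{-1}dg.
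\]
By the Cauchy identity, $Z$ equals $\prod_{i,j}L(1+z_i-z'_j,\pi_0\times\tilde\pi_0)$ times an Euler product that converges absolutely for $|\Re z_i|,|\Re z_j'|\le\frac18$.

\begin{thmA}\label{thm:B}
Let $n\ge2$ and $k\ge0$ satisfy $km<2n$. There is a $\delta=\delta(n)>0$ such that for all primes $q$ and all $z\in\C^{2k}$ with $|z_i|\le\delta$ we have
\begin{multline*}
\E_q\Bigl[\prod_{i\le k}L(\tfrac12+z_i,\pi\times\pi_0)\prod_{j>k}L(\tfrac12-z_j,\tilde\pi\times\tilde\pi_0)\Bigr]\\
=\sum_{\substack{J\subset\{1,\dots,2k\}\\|J|=k}}Z(z_{J^c},z_J)\int\frac{\prod_{j\in J}X_q(z_j,\mu)}{\prod_{j>k}X_q(z_j,\mu)}\,dm_h(\mu)+O_{\pi_0,h}(q^{-\delta}).
\end{multline*}
\end{thmA}

The sum over $J$ is holomorphic near $z=0$. Evaluating it there as in \cite[\S2]{CFKRS}, we obtain
\[
\E_q\bigl[|L(\tfrac12,\pi\times\pi_0)|^{2k}\bigr]=\mathrm P_k(\log q^m)+O(q^{-\delta}).
\]
Here $\mathrm P_k$ is a polynomial of degree $k^2$ with leading coefficient
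\[
\prod_{j=0}^{k-1}\frac{j!}{(k+j)!}\cdot\Bigl(\Res_{s=1}L(s,\pi_0\times\tilde\pi_0)\Bigr)^{k^2}\prod_p\frac{\int_{\mathrm U(n)}|\det(1-p^{-1/2}A_p\otimes g)|^{-2k}\,dg}{L_p(1,\pi_0\times\tilde\pi_0)^{k^2}}.
\]

\begin{rmk}
For $m=1$ we get all the even moments of $L(\frac12+it,\pi)$ up to the $(4n-2)$-th. For $n=2$ this is the analogue of \cite{CL1} for Maass forms. For $n=3$ it is the tenth moment, with Keating--Snaith constant $701149020/25!$. For $k=1$ and $k=2$ we get the second moment on $\GL_n\times\GL_m$ for $m\le 2n-1$ and the fourth moment for $m\le n-1$.
\end{rmk}

\begin{rmk}
The average is over cuspidal representations only. We need no auxiliary supercuspidal place to remove the continuous spectrum, and there is no average over $q$.
\end{rmk}

\begin{rmk}
We do average over the central character, and as in \cite{CIS,CL1,CLMR} this includes a short integral over $t$. Hence Theorem \ref{thm:B} does not contain the moment formula of \cite{DJN}, which is for $\PGL_n$ and has a much smaller error term. We do not obtain an asymptotic formula at $km=2n$, nor a subconvex bound.
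\end{rmk}

\subsection{Proof ideas of Theorem \ref{thm:A}}

We count the vectors of the dual lattice instead. The stabilizer in $P_n$ of a generic dual vector is $\GL_{n-1}$. Unfolding therefore turns the count into a volume term, plus $Q^{-n}$ times the mean square of $S_u(\tau)$ over all $\tau$ of rank $r<n$ and analytic conductor at most $Q$. For $n=2$ this corresponds to switching to the complementary divisor in \cite{CIS}.

The number of short vectors is obviously decreasing in $Q$, although the normalized mean square is not obviously so. We may therefore replace $Q$ by $Q^{1-\eta}$. In the smaller family the functional equation shortens the sums, and the bound improves itself. This kind of recursion goes back to the quadratic large sieve of Heath-Brown \cite{HB}.

The argument fails for a $k$-th power of a Dirichlet polynomial, because one Eisenstein summand of $\tau$ then produces a pole in all $k$ factors at once. In the determinant $S_u$ it produces a pole in only one row. Lemma \ref{lem:hankel} shows that these determinants still control the $k$-th power of the $L$-function. They play the role that Schur functions play in the work of Bump--Gamburd \cite{BG} on random matrices.

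\subsection{Proof ideas of Theorem \ref{thm:B}}

After normalization, both sides of Theorem \ref{thm:B} are symmetric in all $2k$ shifts. We multiply their difference by the Vandermonde determinant and take the Fourier transform in the shifts. The result is antisymmetric, so it is enough to bound it in one Weyl chamber.

In that chamber all but one of the conjectured terms are negligible. The moment becomes $\E_q[S_u\ol{S_{u'}}]$ with $e^{u_i+u'_j}\le q^m$, and the surviving term is its diagonal. Off-diagonal terms come from two distinct lattice vectors of bounded length that are congruent modulo $q$. They force $\Lambda_g$ to contain a non-zero vector of length $O(1/q)$. By Theorem \ref{thm:A} this is rare when $km<2n$.

\part{Preliminaries}

\section{Preliminary Discussion and Notations}

\subsection{General notation}

We write $G_r=\GL_r$. Let $N_r$ be the upper triangular unipotent subgroup, $\delta_r$ the modular character of the Borel subgroup, and $P_r$ the stabilizer of the row vector $e_r=(0,\dots,0,1)$. Let $\psi_0$ be the standard character of $\Q\bs\A$ and $\psi$ the associated generic character of $N_r$. The groups of $\Z_p$-points and the adelic unipotent quotients have volume $1$.

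Implied constants may depend on the ranks, on $k$, $\pi_0$, $\epsilon$ and on fixed test functions. The values of $\epsilon$ (small) and $A$ (large) may change from line to line. A factor $1/2\pi i$ is included in the measure of every contour integral.

\subsection{Lattices}

For $g\in G_r(\A)$ let $\Lambda_g=\{vg_\infty:v\in\Q^r,\ vg_{\mathrm f}\in\hat\Z^r\}$. It has covolume $|\det g|$. Let $\cN(\Lambda,\rho)$ be the number of vectors of $\Lambda$ of length at most $\rho$. In terms of the successive minima $\lambda_i$ we have $\cN(\Lambda,\rho)\asymp\prod_i\max(1,\rho/\lambda_i)$. Together with the theorems of Minkowski and Mahler this gives
\begin{align}
\cN(\Lambda_g,1/Q)&\asymp Q^{-r}|\det g|^{-1}\cN(\Lambda_g^*,Q),\label{eq:dual}\\
\cN(\Lambda,\rho)&\ll(\rho/\rho')\,\cN(\Lambda,\rho')\qquad\text{if }\rho\le\rho'\text{ and }\cN(\Lambda,\rho)>1.\label{eq:scale}
\end{align}

\subsection{Automorphic representations}

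Let $\cA_r$ be the set of isobaric sums $\tau$ of unitary cuspidal representations, of total rank $r$. Central characters are not normalized, and $\cA_0$ is a point. Let $c(\tau)$ be the conductor and $\mu\in\C^r$ the infinitesimal character. We put
\[
C_\infty(\tau)=\prod_a(1+|\mu_a|),\qquad C(\tau)=c(\tau)C_\infty(\tau),\qquad D(s,\tau)=L(\tfrac12+s,\tau\times\pi_0).
\]
We use the following standard facts; see \cite[\S3]{HT} and \cite{LRS,MS,Li}.
\begin{enumerate}
\item[(F1)] The local components of $\tau$ are $\theta$-tempered for some $\theta=\theta(r)<\frac12$.
\item[(F2)] Each summand $\tilde\pi_0|\det|^{it}$ of $\tau$ contributes a simple pole of $D(s,\tau)$ at $s=\frac12-it$, and there are no other poles. For $\Re s\ge-\frac14$ and $|\Re s-\frac12|\ge\epsilon$ we have
\[
D(s,\tau)\ll\bigl(C(\tau)(1+|s|)\bigr)^{A\max(\frac12-\Re s,0)+\epsilon}.
\]
\item[(F3)] On $\Re s=0$ we have $\ol{D(s,\tau)}=\gamma(s,\tau)D(s,\tau)$. Here $\gamma$ is holomorphic for $\Re s\ge0$, and in vertical strips there it is $\ll(C(\tau)^m(1+|s|)^{rm})^{\Re s}$.
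\end{enumerate}

\subsection{Dirichlet polynomials}

Let $\lambda=(\lambda_p)_p$ run over collections of partitions, almost all empty. We write $|\lambda|=\prod_pp^{\lambda_{p,1}+\lambda_{p,2}+\cdots}$, and $\len\lambda$ for the largest number of parts of any $\lambda_p$. Let $s_\lambda(\tau)$ be the product over $p$ of the Schur polynomials $s_{\lambda_p}$, evaluated at the parameters of $L_p(s,\tau)$. For $s\in\C^k$ put $\Pi_s=\boxplus_i\pi_0|\det|^{s_i}$. The Cauchy identity gives
\[
\prod_{i=1}^kD(s_i,\tau)=\sum_\lambda s_\lambda(\Pi_s)s_\lambda(\tau)|\lambda|^{-1/2}.
\]
Since $\pi_0$ is tempered, $s_\lambda(\Pi_s)$ is a sum of $O(|\lambda|^\epsilon)$ terms $n_1^{-s_1}\cdots n_k^{-s_k}$ with $n_1\cdots n_k=|\lambda|$ and coefficients of modulus $1$.

Fix a smooth, even, non-zero function $\phi\ge0$ supported in $[-1,1]$, and let $\Phi(s)=\int\phi(x)e^{sx}dx$. Let $\Delta(s)=\prod_{i<j}(s_i-s_j)$. For $u\in\R^k$ we define
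\[
d_us=\Delta(s)\prod_{i=1}^k\Phi(s_i)e^{u_is_i}\,ds_i,\qquad a_u(\lambda)=|\lambda|^{-1/2}\int_{(0)}s_\lambda(\Pi_s)\,d_us,
\]
and
\begin{equation}\label{eq:S}
S_u(\tau)=\sum_\lambda a_u(\lambda)s_\lambda(\tau)=\int_{(1)}\prod_iD(s_i,\tau)\,d_us.
\end{equation}
We denote by $S_u^0(\tau)$ the same integral over the lines $\Re s_i=0$. Note that $a_u=0$ unless all $u_i\ge-1$. Moreover $a_u(\lambda)\ll|\lambda|^{-1/2+\epsilon}$, and $a_u$ is supported on $|\lambda|\asymp e^{u_1+\dots+u_k}$.

\subsection{Poincar\'e series and spectral decomposition}\label{sec:poincare}

Let $\cS_r=C_c^\infty(N_r(\R)\bs G_r(\R),\psi)$. For $\len\lambda\le r$ let $w_\lambda$ be the left $\psi$-equivariant, right $G_r(\hat\Z)$-invariant function on $G_r(\A_{\mathrm f})$ that is supported on the double coset of $t_\lambda=(p^{\lambda_p})_p$ and has $w_\lambda(t_\lambda)=\delta_r^{1/2}(t_\lambda)$. The $w_\lambda$ are orthonormal. For $W\in\cS_r$ we put
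\[
f_u=f_{u,W}=W\otimes\sum_{\len\lambda\le r}a_u(\lambda)w_\lambda.
\]
In Theorem \ref{thm:A}, $W$ is any fixed element of $\cS_n$. For $f\in C_c^\infty(N_r(\A)\bs G_r(\A),\psi)$ we define
\[
F_f(g)=\sum_{\gamma\in N_r(\Q)\bs P_r(\Q)}f(\gamma g),\qquad \cP f(g)=\sum_{\gamma\in P_r(\Q)\bs G_r(\Q)}F_f(\gamma g),
\]
and
\[
E(f,Q)=\int_{P_r(\Q)\bs G_r(\A)}|F_f(g)|^2\,\cN(\Lambda_g,1/Q)\,dg.
\]
The terms of $\cP f$ are indexed by the non-zero vectors $v=e_r\gamma$. For $f=f_u$, a term vanishes unless $vg_\infty\in\Lambda_g$ and $|vg_\infty|\asymp_W1$.

Let $\hat f(\tau)$ be the linear functional $W'\mapsto\int_{N_r\bs G_r}fW'$ on the $\bar\psi$-Whittaker model of $\tau$. We use the same notation locally. On each local model the Kirillov norm $\int_{N_r\bs P_r}|W'|^2$ is $G_r$-invariant, and the completion is $L^2(N_r\bs P_r,\bar\psi)$ \cite{Be,Ba}.

At a prime $p$, the newvector with $W'(1)=1$ satisfies $W'(p^\lambda)=\delta_r^{1/2}(p^\lambda)s_\lambda(\tau_p)$. This holds for $\len\lambda<r$, and also for $\len\lambda=r$ if $\tau_p$ is unramified \cite{Sh,Mi}. Its Kirillov norm is $\asymp1$ by (F1). We rescale the norm at $p$ so that this vector has norm $1$.

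The Langlands decomposition of $L^2(G_r(\Q)\bs G_r(\A))$ now takes the form
\begin{equation}\label{eq:kuz}
\IP{\cP f,\cP f'}=\int_{\cA_r}\IP{\hat f(\tau),\hat f'(\tau)}\,d\nu(\tau).
\end{equation}
The measure $\nu$ is invariant under twisting by $|\det|^{it}$. Let $d\tau$ be the counting measure on the twist classes of the cuspidal summands $\tau_i$, times the Lebesgue measure on their twists. Put
\[
L^*(\tau)=\prod_i\Res_{s=1}L(s,\tau_i\times\tilde\tau_i)\prod_{i\ne j}L(1,\tau_i\times\tilde\tau_j).
\]
The comparison of automorphic and Whittaker norms in \cite[Lemma 4.1]{JN1} and \cite[Appendix A]{FLO}, together with (F1) at the ramified primes, gives
\begin{equation}\label{eq:nu}
c(\tau)^{-\epsilon}\,d\tau\ll L^*(\tau)\,d\nu(\tau)\ll c(\tau)^\epsilon\,d\tau.
\end{equation}

\section{Auxiliary Results for $\GL_r$}

\subsection{Additive twists}

For a column vector $\xi$ let $\psi_\xi(g)=\psi_0(e_rg\xi)$. We put
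\[
\|f\|_*^2=\int_{N_r\bs G_r}|f(g)|^2|\det g|^{-1}dg.
\]

\begin{lem}\label{lem:planch}
Let $\tau$ be an irreducible generic unitary representation of $G_r(\R)$, or a component of an element of $\cA_r$ at a prime. With constants depending only on $r$, we have
\[
\int\|\widehat{f\psi_\xi}(\tau)\|^2d\xi\asymp\|f\|_*^2,\qquad\|\hat f(\tau)\|^2\ll\vol(e_r\operatorname{supp}f)\,\|f\|_*^2.
\]
\end{lem}

\begin{proof}
For $y=e_rg$ let $l_y$ be the functional $W'\mapsto\int_{N_r\bs P_r}(fW'|\det|^{-1})(pg)\,dp$. Up to a constant $\asymp1$ we have $\widehat{f\psi_\xi}(\tau)=\int\psi_0(y\xi)\,l_y\,dy$. By the invariance of the Kirillov norm,
\[
\|l_y\|^2\asymp\int_{N_r\bs P_r}(|f|^2|\det|^{-2})(pg)\,dp.
\]
Hence $\int\|l_y\|^2dy\asymp\|f\|_*^2$. The two claims follow from Plancherel's theorem and the Cauchy--Schwarz inequality, respectively.
\end{proof}

By the second bound, $\hat f(\tau)$ is defined whenever $\|f\|_*<\infty$ and $e_r\operatorname{supp}f$ is bounded.

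The next lemma locates the mass of the $\xi$-integral at the real place. It is a form of the analytic newvector theory of Jana--Nelson \cite{JNe}; compare also \cite{Ne}.

\begin{lem}\label{lem:arch}
Let $0\ne W\in\cS_r$, and let $\tau$ be an irreducible generic unitary representation of $G_r(\R)$.
\begin{enumerate}
\item For every $A\ge0$ we have $\|\widehat{W\psi_\xi}(\tau)\|\ll_A\bigl((1+|\xi|)/C_\infty(\tau)\bigr)^A$.
\item There is an $A$ such that $\int_{|\xi|\le AC_\infty(\tau)}\|\widehat{W\psi_\xi}(\tau)\|^2d\xi\gg1$.
\end{enumerate}
The first bound is uniform for $W$ in compact subsets of $\cS_r$, and the second in compact subsets of $\cS_r\setminus\{0\}$.
\end{lem}

\begin{proof}
Consider the Capelli operator
\[
\det g\,|\det g|^{-z}\circ\det(\partial/\partial g_{ac})\circ|\det g|^z=\sum_{j=0}^r\fc_jz^j .
\]
The $\fc_j$ are bi-invariant and $\fc_r=1$. We have $\widehat{\fc_jW}(\tau)=c_j\hat W(\tau)$, where $\sum c_jz^j=\prod_a(z+\frac{r-1}2-\mu_a)$. Comparing the Mahler measure of this polynomial with its coefficients gives $\max_j|c_j|\asymp C_\infty(\tau)$.

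Since $\psi_\xi$ depends only on the last row of $g$, we have
\begin{equation}\label{eq:capelli}
\fc_j(W\psi_\xi)=(\fc_jW+\mathcal D_jW)\,\psi_\xi,\qquad\mathcal D_jW\in\mathcal V:=\xi_1\cS_r+\dots+\xi_r\cS_r.
\end{equation}
Iterating this and applying the second bound of Lemma \ref{lem:planch} gives (1).

For (2) we claim that the images of the $\mathcal D_j$ span $\mathcal V$. Assuming this, and using $\fc_r=1$, we can write $\xi_iW\psi_\xi=\sum_j\fc_j(W_{ij}\psi_\xi)$ with $W_{ij}\in\cS_r$. Lemma \ref{lem:planch} then gives
\[
\int|\xi|^2\|\widehat{W\psi_\xi}(\tau)\|^2d\xi\ll C_\infty(\tau)^2,\qquad\int\|\widehat{W\psi_\xi}(\tau)\|^2d\xi\asymp1,
\]
and (2) follows from Chebyshev's inequality.

To prove the claim, put $y=g\xi$ and write the elements of $\mathcal V$ as $\sum_by_b\varphi_b(g)$. As $N_r$ is upper triangular, the first non-zero $\varphi_b$ lies in $\cS_r$. So it suffices to show that $\mathcal D_{b-1}W$ is a non-zero constant multiple of $y_bW$, plus terms in $y_{b+1},\dots,y_r$. By right invariance we may check this at $g=1$.

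There the coefficient of $y_b$ in $\sum_jz^j\mathcal D_jW$ is a non-zero constant times $\partial_b(|\det|^zW)(1)$, where $\partial_b$ is the minor of $(\partial/\partial g_{ac})$ that omits row $r$ and column $b$. We expand by the Leibniz rule. By Cayley's identity, only principal minors can fall on $|\det|^z$, and one of size $j$ produces $z(z+1)\cdots(z+j-1)$. The complementary minor falls on $W$. It has order $r-1-j$, and it has weight $r-b$ if $\partial/\partial g_{ac}$ is given weight $c-a$.

Write $1+x$ as an element of $N_r$ times a lower triangular matrix. This shows that every monomial in the Taylor series of $W(1+x)$ has order at least its weight. The monomials for which equality holds are those of $\psi_0(\sum_ax_{a,a+1})W(1)$. Hence only $j\le b-1$ contributes, and $j=b-1$ contributes $\pm(2\pi i)^{r-b}W(1)$. So the coefficient of $y_b$ has degree at most $b-1$ in $z$, with the required top coefficient. This proves the claim. The $W_{ij}$ depend continuously on $W$, which gives the uniformity.
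\end{proof}

\subsection{Hankel determinants}

We measure the size of $D(s,\tau)$ near $s=0$ by
\[
B(\tau)=1+\sup_{x\in\R}|\Theta_1(x)|,\qquad\Theta_1(x)=\int_{(0)}D(s,\tau)\Phi(s)^2e^{xs}ds.
\]

\begin{lem}\label{lem:hankel}
Let $\tau\in\cA_r$ with $C(\tau)\le Q$.
\begin{enumerate}
\item For $0\le\sigma\le\epsilon$ we have $D(\sigma,\tau)\ll Q^{A\epsilon}B(\tau)$.
\item Let $\cU=[-A\log Q,(\frac m2+\epsilon)\log Q]^k$ with $A$ large. Then
\[
B(\tau)^{2k}\ll Q^\epsilon\Bigl(1+\int_\cU|S^0_u(\tau)|^2du\Bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Theta_0=1$ and
\[
\Theta_j(x)=\det\bigl(\Theta_1^{(a+b)}(x)\bigr)_{0\le a,b<j}=\frac1{j!}\int_{(0)}\Delta(s)^2\prod_{i=1}^jD(s_i,\tau)\Phi(s_i)^2e^{xs_i}ds_i.
\]
Moving the contours to $\Re s_i=\pm\frac14$ gives, for $j\ge1$,
\begin{equation}\label{eq:decay}
\Theta_j(x)\ll Q^Ae^{-|x|/4},\qquad S_u^0(\tau)\ll Q^Ae^{-\|u\|_1/4}.
\end{equation}
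We have $D(\sigma,\tau)\Phi(\sigma)^2=\int\Theta_1(x)e^{-\sigma x}dx$. So (1) follows from $|\Theta_1|\le B(\tau)|\Theta_1|^{8\epsilon}$ and \eqref{eq:decay}.

For (2) let $M_j=\sup|\Theta_j|$. We may assume that $M_1\ge1$ and that $Q$ is large. We show by induction that $M_j/M_{j-1}\gg M_1(\log Q)^{-A}$. The induction hypothesis gives $M_j\ge1/Q$. So by \eqref{eq:decay} there is a $T\ll\log Q$ such that $|\Theta_j(x)|\le M_j/10$ for $|x|\ge T$.

On $[-T,T]$ the function $\log|\Theta_j(x)|+x^2/T^2$ therefore has an interior maximum. At that point $|\Theta_j|\ge M_j/e$ and $\Re(\log\Theta_j)''\le-2/T^2$. Sylvester's identity
\[
\Theta_{j+1}\Theta_{j-1}=\Theta_j^2\,(\log\Theta_j)''
\]
now gives $M_{j+1}M_{j-1}\gg M_j^2/T^2$. This completes the induction, and so $M_1^k\ll Q^\epsilon M_k$.

It remains to bound $\Theta_k(x)$. For $x\le\frac m2\log Q$, write $\Delta(s)\prod\Phi(s_i)=\int w(y)e^{y\cdot s}dy$ with $w$ supported in $[-1,1]^k$. Then
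\[
k!\,\Theta_k(x)=\int w(y)S^0_{y+(x,\dots,x)}(\tau)\,dy.
\]
For $x>\frac m2\log Q$, write instead $\Delta(s)\prod\gamma(s_i,\tau)\Phi(s_i)=\int w_\tau(y)e^{y\cdot s}dy$. By (F3) we have
\[
k!\,\ol{\Theta_k(x)}=\int w_\tau(y)S^0_{y-(x,\dots,x)}(\tau)\,dy,\qquad w_\tau(y)\ll_A\prod_i\min(1,Q^me^{-y_i})^A.
\]
In both cases \eqref{eq:decay} gives $\Theta_k(x)\ll1+\int_\cU|S_u^0(\tau)|\,du$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Polar terms}

Let $\cL_\sigma(\tau)=\int_\R|D(\sigma+iy,\tau)|(1+|y|)^{-A}dy$ with $A$ large.

\begin{lem}\label{lem:polar}
Let $\sigma\in\{0,\epsilon\}$. Let $b(s)$ be a function with values in a Hilbert space that is holomorphic and of norm at most $1$ for $\Re s_i\ge\sigma$. Then for almost all $\tau\in\cA_r$ we have
\[
\int_{(1)}b(s)\prod_iD(s_i,\tau)\,d_us=\int_{(\sigma)}b(s)\prod_iD(s_i,\tau)\,d_us+O(R_u(\tau)).
\]
The integral on the right is $\ll e^{\sigma\sum u_i}\cL_\sigma(\tau)^k$. The function $R_u$ does not depend on $b$. If $w(\tau)\ge0$ is a function of $c(\tau)$ and $C_\infty(\tau)$ that is non-increasing in $C_\infty(\tau)$, then
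\[
\int_{\cA_r}R_u^2\,w\,d\nu\ll\sum_{I}\int_{\cA_{r-|I|m}}\prod_{i\in I}e^{u_i}\prod_{i\notin I}e^{2\sigma_iu_i}\cL_{\sigma_i}(\tau)^2\,c(\tau)^\epsilon w(\tau)\,d\nu(\tau).
\]
Here $I$ runs over the non-empty subsets of $\{1,\dots,k\}$ with $|I|m\le r$. For each $I$, the numbers $\sigma_i\in\{\sigma,\frac12-\epsilon\}$ may be chosen freely.
\end{lem}

\begin{proof}
For almost all $\tau$ the poles of $D(s,\tau)$ are simple. We move the contours one at a time. Because of the factor $\Delta(s)$, two variables never pick up the same pole. Thus a polar term is given by a set $I$ and a decomposition
\[
\tau=\tau'\boxplus\mathop{\boxplus}_{i\in I}\tilde\pi_0|\det|^{it_i},
\]
the residues being taken at $s_i=\frac12-it_i$ for $i\in I$. We put the other variables on the lines $\Re s_i=\sigma_i$. There $D(s_i,\tau)/D(s_i,\tau')$ is polynomially bounded in $s_i$ and $t=(t_j)_{j\in I}$. By the rapid decay of $\Phi$, the polar term is
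\[
\ll(1+|t|)^{-A}|\Delta(t)|\prod_{i\in I}e^{u_i/2}|\rho_i|\prod_{i\notin I}e^{\sigma_iu_i}\cL_{\sigma_i}(\tau'),
\]
where
\[
\rho_i=L(1-it_i,\tau'\times\pi_0)\prod_{j\in I\setminus\{i\}}L(1+it_j-it_i,\tilde\pi_0\times\pi_0).
\]
We let $R_u(\tau)$ be the sum of these bounds.

The factors $|L(1-it_i,\tau'\times\pi_0)|^2$ also occur in $L^*(\tau)$, and they cancel:
\[
\frac{|\Delta(t)|^2\prod_i|\rho_i|^2}{L^*(\tau)}\asymp\frac1{L^*(\tau')}\prod_{i\ne j}\bigl|(t_i-t_j)L(1+it_j-it_i,\tilde\pi_0\times\pi_0)\bigr|.
\]
The last product is polynomially bounded in $t$. We also have $c(\tau)=c(\tau')$, $w(\tau)\le w(\tau')$ and $d\tau\asymp dt\,d\tau'$. The lemma follows from \eqref{eq:nu} after integrating over $t$.
\end{proof}

\part{Counting Short Vectors}

\section{Unfolding the Count}

For a test function $f$ on $G_r(\A)$ supported where $e_rg_{\mathrm f}\in\hat\Z^r$, and for an integer $c\ge1$, we put
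\[
U(f;c,T)=\sum_{\xi_{\mathrm f}\in c^{-1}\hat\Z^r/\hat\Z^r}\ \int_{1+|\xi_\infty|^2\le T^2}\|\cP(f\psi_\xi)\|^2\,d\xi_\infty.
\]
For $r=0$ this is $|f|^2\1_{T\ge1}$.

\begin{lem}\label{lem:unfold}
Let $W\in\cS_n$ and $f=f_{u,W}$. Then
\[
Q^nE(f,Q)\asymp\|f\|_*^2+\sum_{r=0}^{n-1}\sum_\kappa\sum_{c\ge1}\iint U\Bigl(f_{\kappa,t,o};c,\frac{|t_1|Q}{cd}\Bigr)\,dt\,do.
\]
Here $o\in\mathrm O(n)$, and $t$ runs over the real diagonal matrices with $t_1=\dots=t_{r+1}$. The index $\kappa$ runs over the collections of partitions with $\len\kappa\le n$ and $\kappa_{p,1}=\dots=\kappa_{p,r+1}$, and $d=\prod_pp^{\kappa_{p,1}}$. The test function on $G_r(\A)$ is
\begin{align*}
f_{\kappa,t,o}&=W_{t,o}\otimes\sum_{\len\lambda\le r}|\kappa|^{1/2}a_u(\lambda+\kappa)w_\lambda,\\
W_{t,o}(x)&=\bigl(\delta_n(t)|\det t|\,|\det x|^{n-r}\bigr)^{-1/2}W\bigl(\diag(x,1)\,to\bigr).
\end{align*}
\end{lem}

\begin{proof}
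Let $U_r\subset N_n$ be the subgroup whose upper left block of size $r+1$ is the identity. Put
\[
F_r(g)=\sum_{\gamma\in N_r(\Q)\bs G_r(\Q)}f(\diag(\gamma,1)g),
\]
so that $F_{n-1}=F_f$ and $F_0=f$. Let $\Psi$ be the indicator function of $\{|x|\le Q\}\times\hat\Z^n$. Let $\vartheta_r(g)=\sum_x\Psi(g^{-1}x)$, where $x$ runs over the rational column vectors supported in the first $r$ coordinates. Define
\[
I_r=\int_{P_{r+1}(\Q)U_r(\A)\bs G_n(\A)}|F_r|^2\,\vartheta_{r+1}\,|\det|^{-1},\qquad I_{-1}=\|f\|_*^2.
\]
By \eqref{eq:dual} we have $Q^nE(f,Q)\asymp I_{n-1}$.

For $r\ge1$, the Fourier expansion of $F_r$ along $U_r\bs U_{r-1}$ is
\[
F_r(g)=\sum_{\gamma\in P_r(\Q)\bs G_r(\Q)}F_{r-1}(\diag(\gamma,1)g).
\]
The function $\vartheta_r$ is left invariant under $G_r(\Q)U_{r-1}(\A)$. So by Parseval, the part $\vartheta_r$ of $\vartheta_{r+1}$ contributes $I_{r-1}$ to $I_r$. The other vectors form one $P_{r+1}(\Q)$-orbit for each value $j\in\Q^\times$ of the $(r+1)$-th coordinate, with stabilizer $G_r(\Q)$. Hence, for all $r\ge0$,
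\[
I_r-I_{r-1}=\sum_{j\in\Q^\times}\int_{G_r(\Q)U_r(\A)\bs G_n(\A)}|F_r(g)|^2\,\Psi(jg^{-1}\mathbf e)\,|\det g|^{-1}dg,
\]
where $\mathbf e$ is the $(r+1)$-th standard column vector.

We use the coordinates $g=\diag(x,1)\,n(\xi)\,to$. Here $x\in G_r(\A)$, the unipotent matrix $n(\xi)$ has $\xi\in\A^r$ in column $r+1$, $t$ is an adelic diagonal matrix with $t_1=\dots=t_{r+1}$, and $o$ lies in the maximal compact subgroup. Up to a constant, the measure is $|\det x|^{r+1-n}\delta_n(t)^{-1}dx\,d\xi\,dt\,do$. We have
\[
f(g)=\psi_\xi(x)f(\diag(x,1)to),\qquad g^{-1}\mathbf e=t_1^{-1}o^{-1}(-\xi,1,0)^\top .
\]
By the support of $f$ we may take $t_{\mathrm f}=t_\kappa$. Then $\Psi$ imposes the conditions $j=\pm cd$ with $c\in\mathbb N$, $c\xi_{\mathrm f}\in\hat\Z^r$, and $cd(1+|\xi_\infty|^2)^{1/2}\le|t_{1,\infty}|Q$. The integral over $x$ equals $\|\cP(f_{\kappa,t,o}\psi_\xi)\|^2$, which proves the lemma.
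\end{proof}

The same use of Parseval, without $\vartheta_r$, gives the familiar isometry
\begin{equation}\label{eq:iso}
\IP{F_f,F_{f'}}_{P_n(\Q)\bs G_n(\A)}=\IP{f,f'}_{N_n(\A)\bs G_n(\A)}.
\end{equation}

\begin{lem}\label{lem:lower}
Let $r\ge1$ and $Q,T\ge1$. For non-zero $W\in\cS_{r+1}$ and $W'\in\cS_r$ we have
\begin{align}
\int_{\tau\in\cA_r,\ C(\tau)\le Q}|S_u|^2d\nu&\ll Q^{r+1}E(f_{u,W},Q),\label{eq:low1}\\
\int_{\tau\in\cA_r,\ c(\tau)=c,\ C_\infty(\tau)\le T}|S_u|^2d\nu&\ll(cT)^rE(f_{u,W'},cT).\label{eq:low2}
\end{align}
\end{lem}

\begin{proof}
Let $f=f_{u,W'}$. We first show that for $A$ large,
\begin{equation}\label{eq:Ulow}
\int_{c(\tau)=c,\ C_\infty(\tau)\le T}|S_u|^2d\nu\ll U(f;c,AT).
\end{equation}
We expand $U$ by \eqref{eq:kuz}. For the $\tau$ on the left, the archimedean factor is $\gg1$ by Lemma \ref{lem:arch}(2). Let $\1_x$ be the indicator function of $e_rg_{\mathrm f}\equiv x\bmod c$, and let $V_c\le c^r$ be the number of primitive vectors modulo $c$. These vectors form a single $G_r(\hat\Z)$-orbit. So the finite factor is
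\[
\sum_{\xi_{\mathrm f}}\|\widehat{f_{\mathrm f}\psi_{\xi_{\mathrm f}}}(\tau)\|^2=c^r\sum_{x\bmod c}\|\widehat{f_{\mathrm f}\1_x}(\tau)\|^2\ge V_c^2\,\|\widehat{f_{\mathrm f}\1_{e_r}}(\tau)\|^2.
\]
The last functional takes the value $V_c^{-1}S_u(\tau)$ on the newvector. Here we use that $s_\lambda(\tau_p)=0$ if $\tau_p$ is ramified and $\lambda$ has $r$ parts. This proves \eqref{eq:Ulow}.

For \eqref{eq:low1} we apply Lemma \ref{lem:unfold} with $n=r+1$ and with $Q$ replaced by a large multiple of $Q$. We keep only the terms of rank $r$ with $\kappa=\emptyset$, and we restrict $(t,o)$ to a compact set of positive measure on which $W_{t,o}\neq0$. We then sum \eqref{eq:Ulow} over $c\le Q$ with $T=Q/c$. Since $E(f,Q)$ is non-increasing in $Q$, we get \eqref{eq:low1}.

For \eqref{eq:low2} we write $\cP(f\psi_\xi)(g)=\sum_vF_v\,\psi_0(vg\xi)$, where $F_v=F_f(\gamma g)$ and $v=e_r\gamma$. We majorize the ball $|\xi_\infty|\le AT$ by a non-negative function of mass $O(T^r)$ whose Fourier transform is supported in the ball of radius $1/T$. After opening the square, only the pairs $v,v'$ with $(v-v')g_\infty\in c\Lambda_g$ and $|(v-v')g_\infty|\le1/T$ remain. So the sum and integral over $\xi$ is
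\[
\ll(cT)^r\,\cN(\Lambda_g,1/cT)\sum_v|F_v|^2.
\]
Integrating over $g$ gives $U(f;c,AT)\ll(cT)^rE(f,cT)$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

For $k=0$ we have $S_u=1$ and $E(f_u,Q)\le E(f_u,1)\ll1$. So Lemma \ref{lem:lower} gives
\begin{equation}\label{eq:mass}
\nu\{\tau\in\cA_r:C(\tau)\le Q\}\ll Q^{r+1},\quad\nu\{\tau\in\cA_r:c(\tau)=c,\ C_\infty(\tau)\le T\}\ll(cT)^r.
\end{equation}
Let $\beta(r,k)$ be the infimum of the numbers $\beta\ge r+1$ such that
\[
\int_{\tau\in\cA_r,\ C(\tau)\le Q}B(\tau)^{2k}d\nu(\tau)\ll Q^\beta.
\]
It is finite by \eqref{eq:mass} and \eqref{eq:decay}.

We will use the following observation without further comment. Up to $Q^\epsilon$, such a bound for $B^{2k}$ also holds for $\cL_0^{2k}$ and $\cL_\epsilon^{2k}$. This follows from Lemma \ref{lem:hankel}(1), H\"older's inequality and the invariance of $\nu$ under twists. The same applies to the families with fixed $c(\tau)$.

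\begin{lem}\label{lem:upper}
Let $W\in\cS_n$. If $1\le Y\le Q^A$ and $e^{u_i}\le Y$ for all $i$, then
\[
Q^nE(f_{u,W},Q)\ll Q^\epsilon\Bigl(Y^k+\sum_{r<n}\ \sum_{0\le\ell\le\min(k,r/m)}Y^\ell Q^{\beta(r-\ell m,k-\ell)}\Bigr).
\]
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:unfold}. The first term is $\ll\sum_\lambda|a_u(\lambda)|^2|\lambda|\ll Y^{k+\epsilon}$. In the other terms $t$ lies in a compact set, so $cd\ll Q$. For each $d$ there are $O(d^\epsilon)$ choices of $\kappa$. We expand $U$ by \eqref{eq:kuz}.

The function $f_{\kappa,t,o}\psi_\xi$ is right invariant under a conjugate of the transpose of $\{g\in G_r(\hat\Z):e_rg\equiv e_r\bmod c\}$. So only $\tau$ with $c(\tau)\mid c$ contribute \cite{JPSS}. The finite part of $f_{\kappa,t,o}$ is $\int_{(1)}\otimes_pf_{s,p}\,d_us$, where
\[
f_{s,p}=\sum_{\lambda=\lambda_p}s_{\lambda+\kappa_p}(\Pi_s)|\lambda|^{-1/2}w_\lambda.
\]
For $p\nmid cd$, the functional $\hat f_{s,p}(\tau)$ is the Euler factor at $p$ of $\prod_iD(s_i,\tau)$, times a unit vector. For $p\mid cd$ and $\Re s_i\ge\epsilon$, Lemma \ref{lem:planch} gives
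\begin{equation}\label{eq:localbound}
\sum_{\xi\in\Q_p^r/\Z_p^r}\|\widehat{f_{s,p}\psi_\xi}(\tau)\|^2\ll\|f_{s,p}\|_*^2=\sum_{\lambda=\lambda_p}|s_{\lambda+\kappa_p}(\Pi_s)|^2\ll_\epsilon1.
\end{equation}
The reciprocal of the Euler factor is also bounded there, by (F1) and the temperedness of $\pi_0$. Hence the finite part of $\widehat{f_{\kappa,t,o}\psi_\xi}(\tau)$, viewed as a vector indexed by $\xi_{\mathrm f}$, is an integral as in Lemma \ref{lem:polar} with $\|b\|\ll Q^\epsilon$. Its squared norm is therefore $\ll Q^\epsilon(\cL_\epsilon(\tau)^{2k}+R_u(\tau)^2)$.

The archimedean integral is $O(1)$ by Lemma \ref{lem:planch}. By Lemma \ref{lem:arch}(1) it decays rapidly once $cd\,C_\infty(\tau)>Q^{1+\epsilon}$. After summing over $c$ and $\kappa$, the total weight of $\tau$ is thus
\[
\ll w(\tau):=\frac{Q^{1+\epsilon}}{C(\tau)}\Bigl(1+\frac{C(\tau)}{Q^{1+\epsilon}}\Bigr)^{-A}.
\]
We apply Lemma \ref{lem:polar} with all $\sigma_i=\epsilon$ and split $C(\tau)$ into dyadic ranges. Since all the exponents $\beta$ are at least $1$, the lemma follows.
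\end{proof}

\begin{prop}\label{prop:beta}
For all $r,k\ge0$ we have $\beta(r,k)\le\max(r+1,km/2)$.
\end{prop}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Put $n=r+1$, $\beta=\beta(r,k)$ and $\beta_0=\max(n,km/2)$, and suppose that $\beta>\beta_0$. Let $u\in\cU$ and $Y=Q^{m/2+\epsilon}$. If $r'\le r$ and $(r',\ell)\ne(r,0)$, the induction hypothesis gives
\[
Y^\ell Q^{\beta(r'-\ell m,k-\ell)}\le Q^{\ell m/2+\max(n-\ell m,\,(k-\ell)m/2)+\epsilon}\le Q^{\beta_0+\epsilon}.
\]
Let $\eta>0$ be small and $Q_1=Q^{1-\eta}$. We use Lemma \ref{lem:polar} with $b=1$, then \eqref{eq:low1}, then the inequality $E(f_u,Q)\le E(f_u,Q_1)$, and finally Lemma \ref{lem:upper} at $Q_1$. This gives
\[
\int_{C(\tau)\le Q}|S^0_u|^2d\nu\ll Q^{\beta_0+\epsilon}+Q^nE(f_u,Q_1)\ll Q^{n\eta+\epsilon}\bigl(Q^{\beta_0}+Q_1^\beta\bigr).
\]
By Lemma \ref{lem:hankel}(2) and \eqref{eq:mass} we deduce that
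\[
\beta\le\max\bigl(\beta_0+n\eta,\ \beta-\eta(\beta-n)\bigr).
\]
As $\beta>\beta_0\ge n$, this is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We insert Proposition \ref{prop:beta} into Lemma \ref{lem:upper}. The assumptions on $Y$ give $Y^\ell Q^{n-\ell m}\le Q^n$ and $Y^\ell Q^{(k-\ell)m/2}\le Y^k$.
\end{proof}

We record a consequence for a fixed conductor.

\begin{prop}\label{prop:fixed}
For all $r,k\ge0$ and $c,T\ge1$ we have
\[
\int_{\tau\in\cA_r,\ c(\tau)=c,\ C_\infty(\tau)\le T}B(\tau)^{2k}d\nu(\tau)\ll(cT)^{\max(r,\,km/2)+\epsilon}.
\]
\end{prop}

\begin{proof}
Let $Q=cT$ and $u\in\cU$. By \eqref{eq:low2} and Theorem \ref{thm:A}, the bound holds with $|S_u|^2$ in place of $B^{2k}$. By Lemma \ref{lem:polar} and induction on $r$, it holds for $|S^0_u|^2$ as well, because
\[
\ell m/2+\max(r-\ell m,(k-\ell)m/2)\le\max(r,km/2).
\]
We conclude by Lemma \ref{lem:hankel}(2) and \eqref{eq:mass}.
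\end{proof}

\part{Moment Asymptotics}

\section{Local Choices}\label{sec:choices}

From now on $n\ge2$, $km\le2n-1$, and $q$ is a large prime. We put
\[
V=q^n-1,\qquad N=m\log q,\qquad\alpha=\frac1{4n}.
\]
We let $\eta>0$ be sufficiently small in terms of $n$. In exponents, the constant in $O(\eta)$ depends only on $n$.

Fix a right $\mathrm O(n)$-invariant $W_0\in\cS_n$ of $L^2$-norm $1$, and define
\[
h(\pi_\infty)=\|\hat W_0(\pi_\infty)\|^2.
\]
By Lemma \ref{lem:arch}(1), $h$ decays rapidly. By the Whittaker--Plancherel theorem \cite[Chapter 15]{Wa}, its product $dm_h$ with the Plancherel measure is the spectral measure of $W_0$. This is a probability measure supported on $\Re\mu=0$.

Fix $\theta(n)<\theta_1<\frac12$ and a large constant $A_0=A_0(n)$. We call $H(\mu)$ a \emph{multiplier} if it is symmetric, holomorphic for $|\Re\mu_a|\le\theta_1$, and $O((1+|\mu|)^{A_0})$ there.

\begin{lem}\label{lem:mult}
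There is an $\eta'>0$, depending on $\eta$ and $n$, with the following property. For every multiplier $H$ there is a right $\mathrm O(n)$-invariant $W_1\in\cS_n$ with $\hat W_1=H_1\hat W_0$, where
\[
H(\mu)-H_1(\mu)\ll q^{-\eta'}(1+|\mu|)^{A_0+2}\qquad\text{for }|\Re\mu_a|\le\theta(n).
\]
On the support of $W_1$ we have $|e_ng|\ll q^\eta$ and $|\det g|=q^{O(\eta)}$.
\end{lem}

\begin{proof}
Replacing $H$ by $H\exp(q^{-\eta'}\sum\mu_a^2)$ causes an admissible error. The new function equals $\int\varphi(x)e^{\mu\cdot x}dx$ with $\varphi(x)\ll q^{A\eta'}e^{-\theta_1\|x\|_1}$. We cut $\varphi$ off smoothly and symmetrically between $\|x\|_1=\frac\eta2\log q$ and $\|x\|_1=\eta\log q$, and let $H_1$ be the transform of the result. The error is again admissible if $\eta'$ is small.

By the spherical Paley--Wiener theorem \cite[Chapter IV, \S7]{He}, $H_1$ is the spherical transform of a smooth bi-$\mathrm O(n)$-invariant function supported where $\|g^{\pm1}\|\le q^\eta$. We let $W_1$ be the corresponding convolution of $W_0$.
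\end{proof}

We now fix a multiplier $H$ and points $u,u'\in[-1,\infty)^k$ such that
\begin{equation}\label{eq:range}
u_i+u'_j\le N+\eta\log q,\qquad u'_j\le\tfrac12(N+\eta\log q)\qquad\text{for all }i,j.
\end{equation}
Let $\1_q$ be the indicator function of $e_ng_q\equiv e_n\bmod q$. Our test functions are
\[
f=f_{u,W_1}\1_q,\qquad f'=f_{u',W_0}\1_q.
\]
Let $\mathrm{pr}$ be the projection onto the part of \eqref{eq:kuz} with $\tau\in\fF(q)$. For such $\tau$, both $\hat f(\tau)$ and $\hat f'(\tau)$ factor through the projection onto the newvector at the finite places. Hence
\begin{equation}\label{eq:spectralside}
V\IP{\cP f,\mathrm{pr}\,\cP f'}=\E_q[H_1S_u\ol{S_{u'}}].
\end{equation}
Write $\IP{a_u,a_{u'}}=\sum_{\len\lambda\le n}a_u(\lambda)\ol{a_{u'}(\lambda)}$. The factor $\1_q$ removes only terms with $q^n\mid|\lambda|$. So we have
\begin{equation}\label{eq:diagonal}
V\IP{f,f'}=\IP{a_u,a_{u'}}\int H_1\,dm_h+O(q^{-n+\epsilon}),\qquad V\|f\|^2+V\|f'\|^2\ll q^\epsilon.
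\end{equation}

For general $\tau$ we have $\hat f(\tau)=0$ unless $c(\tau)\mid q$. As in \eqref{eq:localbound}, we have $\|f_{s,q}\1_q\|_*^2\ll q^{-n}$ for $\Re s_i\ge\epsilon$. So the second bound of Lemma \ref{lem:planch} gives $\|\widehat{f_{s,q}\1_q}(\tau)\|\ll q^{-n}$. Lemmas \ref{lem:polar} and \ref{lem:arch}(1) then give
\begin{equation}\label{eq:pointwise}
V\|\hat f(\tau)\|^2\ll_A q^{-n+\epsilon}C_\infty(\tau)^{-A}\bigl(\cL_\epsilon(\tau)^{2k}+R_u(\tau)^2\bigr).
\end{equation}
The same holds for $f'$ and $u'$.

\section{Bounding the Off-diagonal and the Continuous Spectrum}

\subsection{Lattices with a short vector}

Let
\[
\Omega=\{g\in G_n(\A):\cN(\Lambda_g,q^{\alpha-1})>1\}.
\]
It is left $G_n(\Q)$-invariant and right $G_n(\hat\Z)$-invariant. Suppose that $v\ne v'$ each index a non-zero term of $\cP f(g)$ or of $\cP f'(g)$. Then $(v-v')g_\infty/q$ is a non-zero vector of $\Lambda_g$ of length $O(q^{\eta-1})$, so $g\in\Omega$. Hence outside $\Omega$ at most one $v$ contributes. Unfolding and using \eqref{eq:iso}, we get
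\begin{gather}
\IP{\cP f,\cP f'}-\IP{f,f'}=\IP{\cP f,\1_\Omega\cP f'}-\IP{F_f,\1_\Omega F_{f'}},\label{eq:offdiag}\\
\|(1-\1_\Omega)\cP f'\|\le\|f'\|.\label{eq:good}
\end{gather}

\begin{lem}\label{lem:short}
We have $V\|\1_\Omega\cP f'\|^2+V\|\1_\Omega F_{f'}\|^2\ll q^{-\alpha+O(\eta)}$.
\end{lem}

\begin{proof}
By the discussion above, $\cP f'(g)$ has at most $\cN(\Lambda_g,q^{\alpha-1})$ non-zero terms. We apply the Cauchy--Schwarz inequality and average $\1_q$ over $G_n(\Z_q)$. With $Q=q^{1-2\alpha}$, we find by \eqref{eq:scale} that the left side is
\[
\ll\int_{P_n(\Q)\bs\Omega}|F_{f_{u',W_0}}(g)|^2\,\cN(\Lambda_g,q^{\alpha-1})\,dg\ll q^{-\alpha}E(f_{u',W_0},Q).
\]
We apply Theorem \ref{thm:A} with $Y=q^{(m+\eta)/2}$. Since $km\le2n-1$, we have $Y^k\le q^{n-1/2+O(\eta)}=Q^nq^{O(\eta)}$. The lemma follows.
\end{proof}

\subsection{The longer polynomial}

Some of the $u_i$ may be close to $N$, and then Theorem \ref{thm:A} is too weak for $f$. We bound $\cP f$ spectrally instead.

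\begin{lem}\label{lem:long}
If $\sum u_i\le\sum u_j'+O(\eta\log q)$, then $V\|\cP f\|^2\ll q^{O(\eta)}$.
\end{lem}

\begin{proof}
We integrate \eqref{eq:pointwise}. The term $\cL_\epsilon^{2k}$ contributes $O(q^\epsilon)$ by Proposition \ref{prop:fixed}.

For $R_u^2$ we use Lemma \ref{lem:polar}. Given $I$ with $|I|=\ell$, let $I'$ consist of the $\ell'=\min(\ell,k-\ell)$ indices outside $I$ with the smallest $u_i$. For $i\in I'$ we take $\sigma_i=\frac12-\epsilon$ and bound $\cL_{\sigma_i}(\tau)\ll C(\tau)^{A\epsilon}$ by (F2). For the remaining $\max(k-2\ell,0)$ indices we take $\sigma_i=\epsilon$. Since $(k-2\ell)m/2\le n-\ell m$, Proposition \ref{prop:fixed} bounds the contribution of $I$ by
\[
q^{-\ell m+\epsilon}\exp\sum_{i\in I\cup I'}u_i.
\]

Let $u^*=\max u_i$. By \eqref{eq:range} and our assumption, the average of the $u_i$ is at most $N-u^*+O(\eta\log q)$. The set $I\cup I'$ contains the indices of the $\ell'$ smallest $u_i$. Also $\ell'\le\ell$ and $u^*\le N+O(\eta\log q)$. Therefore
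\[
\sum_{i\in I\cup I'}u_i\le\ell u^*+\ell'(N-u^*)+O(\eta\log q)\le\ell N+O(\eta\log q),
\]
which proves the lemma.
\end{proof}

\subsection{Removing the continuous spectrum}

By \eqref{eq:nu}, the weight of an Eisenstein series involves reciprocals of Rankin--Selberg $L$-values at $1$. No adequate individual lower bound for these values is known. We use the following two results instead. In both, cuspidal representations are normalized to have central character trivial on $\R_+$, and $A$ depends only on the ranks.
\begin{itemize}
\item There are $O(Q^A)$ cuspidal $\tau$ of a given rank with $C(\tau)\le Q$ \cite[Theorem A.1]{BTZ}.
\item For cuspidal $\rho$ and $T\ge1$, the functions $L(s,\tau\times\rho)$ with $\tau$ as above have in total $O((C(\rho)QT)^{A(1-\sigma)+\epsilon})$ zeros in $\Re s\ge\sigma$, $|\Im s|\le T$ \cite[Theorem 1.1]{HT}.
\end{itemize}

\begin{lem}\label{lem:eis}
We have $V\|(1-\mathrm{pr})\cP f'\|^2\ll q^{-\alpha+O(\eta)}$.
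\end{lem}

\begin{proof}
Consider pairs of cuspidal representations $\tau_2,\rho$ of ranks less than $n$, with $c(\tau_2)=q$, $c(\rho)=1$ and $C_\infty(\tau_2),C_\infty(\rho)\le q^\eta$. Call $\tau_2$ \emph{exceptional} if for some such $\rho$ the entire function $L(s,\tau_2\times\tilde\rho)$ has a zero with $\Re s\ge1-\eta$ and $|\Im s|\le3$. By the two results above, there are $O(q^{O(\eta)})$ exceptional $\tau_2$ up to twists by $|\det|^{it}$. Let $\mathcal X$ consist of the restrictions of their central characters to $\Z_q^\times$, together with the trivial character.

If $\tau_2$ is not exceptional, we apply the Borel--Carath\'eodory and three circles theorems on discs centered at $3$. They give $\log L(1,\tau_2\times\tilde\rho)=o(\log q)$.

\emph{Central characters outside $\mathcal X$.} We integrate \eqref{eq:pointwise} for $f'$. By Lemma \ref{lem:polar} with all $\sigma_i=\epsilon$ and by Proposition \ref{prop:fixed}, the term $R_{u'}^2$ contributes
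\[
\ll q^{-n+O(\eta)}\sum_{1\le\ell\le k}q^{\ell m/2+\max(n-\ell m,\,(k-\ell)m/2)}\ll q^{-1/2+O(\eta)}.
\]
In the term $\cL_\epsilon^{2k}$ we may assume that $C_\infty(\tau)\le q^\eta$. As $\tau\notin\fF(q)$ has ramified central character, we have $\tau=\tau_1\boxplus\tau_2$. Here $c(\tau_1)=1$, and $\tau_2$ is cuspidal, of conductor $q$, of rank less than $n$ and not exceptional. By \eqref{eq:nu} we have $d\nu(\tau)\ll q^\epsilon d\nu(\tau_1)\,d\nu(\tau_2)$. The integral over $\tau_1$ is $\ll q^{O(\eta)}$ by (F2) and \eqref{eq:mass}. By Proposition \ref{prop:fixed} for $\tau_2$, the total is
\[
\ll q^{-n+\max(n-1,\,km/2)+O(\eta)}\ll q^{-1/2+O(\eta)}.
\]

\emph{Central characters in $\mathcal X$.} By Lemma \ref{lem:short} we may replace $\cP f'$ by $\varphi=(1-\1_\Omega)\cP f'$. Fix $g\notin\Omega$, and let $(\Z/q)^\times$ act through the center of $G_n(\Z_q)$. Each $z\in(\Z/q)^\times$ with $\varphi(gz)\ne0$ gives a non-zero vector of length $O(1)$ in the lattice
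\[
\Lambda'=\{vg_\infty\in\Lambda_g:vg_q\in\Z_qe_n+q\Z_q^n\}.
\]
Distinct $z$ give distinct vectors.

The lattice $q\Lambda_g$ has index $q$ in $\Lambda'$ and has no non-zero vector of length at most $q^\alpha$. Hence $\cN(\Lambda',q^\alpha/2)\le q$. By \eqref{eq:scale}, there are only $O(q^{1-\alpha})$ such $z$. By the Cauchy--Schwarz inequality, each isotypic component of $\varphi$ under $(\Z/q)^\times$ has squared norm $\ll q^{-\alpha}\|\varphi\|^2$. We sum over $\mathcal X$ and conclude by \eqref{eq:good} and \eqref{eq:diagonal}.
\end{proof}

\subsection{Combining estimates}

\begin{prop}\label{prop:main}
There are $\eta,\delta>0$, depending only on $n$, with the following property. For every multiplier $H$ and all $u,u'\in\R^k$ with $u_i+u'_j\le N+\eta\log q$ for all $i,j$, we have
\[
\E_q[HS_u\ol{S_{u'}}]=\IP{a_u,a_{u'}}\int H\,dm_h+O(q^{-\delta}).
\]
\end{prop}

\begin{proof}
For $\pi\in\fF(q)$ the function $D(s,\pi)$ is entire, so $S_u(\pi)\ll\cL_0(\pi)^k$. Proposition \ref{prop:fixed} therefore gives, uniformly for all $u\in\R^k$,
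\begin{equation}\label{eq:trivial}
\E_q\bigl[(1+|\mu|)^A|S_u|^2\bigr]\ll q^\epsilon.
\end{equation}

Both sides of the proposition vanish unless all $u_i,u_j'\ge-1$. Complex conjugation interchanges $u$ and $u'$, and replaces $H$ by the multiplier $\ol{H(-\bar\mu)}$. So we may assume \eqref{eq:range}. By Lemma \ref{lem:mult} and \eqref{eq:trivial} we may replace $H$ by $H_1$. By \eqref{eq:spectralside} and \eqref{eq:diagonal} it remains to show that
\[
V\IP{\cP f,\mathrm{pr}\,\cP f'}-V\IP{f,f'}\ll q^{-\delta}.
\]

On the support of $f$ we have $|\det g|=e^{-\sum u_i}q^{O(\eta)}$, and similarly for $f'$. Since $\fF(q)$ is stable under twisting, $\mathrm{pr}$ commutes with multiplication by functions of $|\det g|$. So both inner products vanish unless the hypothesis of Lemma \ref{lem:long} holds. If it holds, then \eqref{eq:offdiag}, \eqref{eq:diagonal} and Lemmas \ref{lem:short}--\ref{lem:eis} bound the difference by $q^{-\alpha/2+O(\eta)}$. We conclude by taking $\eta$ small.
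\end{proof}

\section{Proof of Theorem \ref{thm:B}}

Fix $0<c_0\le\frac18$ with $\theta_1+c_0<\frac12$. Put $X(z,\mu)=q^{mz}X_q(z,\mu)$, which does not depend on $q$. As $\pi_{0,\infty}$ is tempered, $X^{\pm1}$ is holomorphic and of polynomial growth for $|\Re z|\le c_0$ and $|\Re\mu_a|\le\theta_1$.

Let $z^0$ be the point at which we want to prove the theorem, and put $H_0(\mu)=\prod_{j>k}X(z^0_j,\mu)^{-1}$. For $z\in\C^{2k}$ and $|J|=k$ we define
\begin{align*}
M(z)&=\E_q\Bigl[H_0\,\varepsilon_\pi^{-k}\prod_{i=1}^{2k}D(z_i,\pi)\Bigr],\\
M_J(z)&=Z(z_{J^c},z_J)\int H_0(\mu)\prod_{j\in J}X_q(z_j,\mu)\,dm_h(\mu),
\end{align*}
and $\mathcal E=M-\sum_JM_J$. The function $\mathcal E$ is symmetric in all $2k$ variables. By \eqref{eq:FE}, the error term in Theorem \ref{thm:B} at $z^0$ equals $\mathcal E(z^0)\prod_{j>k}q^{mz_j^0}$. So it suffices to show that $\mathcal E(z)\ll q^{-\delta}$ on a fixed neighborhood of $0$, uniformly in $z^0$.

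For a function $\Psi(z)$ and $x\in\R^{2k}$ we put
\[
\Psi^\sharp(x)=\int_{(0)}\Psi(z)\Delta(z)\prod_{i=1}^{2k}\Phi(z_i)^2e^{x_iz_i}dz_i.
\]
The factor $\Delta(z)$ cancels the poles of each $M_J$. Moving the contours to $\Re z_i=\pm c_0$, we get
\begin{equation}\label{eq:tails}
M^\sharp(x)\ll q^Ae^{-c_0\|x\|_1},\qquad M_J^\sharp(x)\ll e^{-c_0\|x-N\1_J\|_1},
\end{equation}
where $\1_J\in\R^{2k}$ is the indicator vector of $J$. We claim that, for some $\delta>0$,
\begin{equation}\label{eq:claim}
\mathcal E^\sharp(x)\ll q^{-\delta}\qquad\text{for all }x\in\R^{2k}.
\end{equation}

By \eqref{eq:tails} we may assume that $\|x\|_1\ll\log q$. Since $\mathcal E^\sharp$ is antisymmetric, we may also assume that $x_1\le\dots\le x_{2k}$. Let $J_0=\{k+1,\dots,2k\}$. If $J\ne J_0$, there are indices $i\le k<j$ with $i\in J$ and $j\notin J$. As $x_i\le x_j$, we have $|x_i-N|+|x_j|\ge N$. So $M_J^\sharp(x)\ll q^{-c_0}$ by \eqref{eq:tails}.

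It remains to compare $M^\sharp$ with $M_{J_0}^\sharp$. Write $z=(s,-s')$, $u_i=x_i$ and $u'_j=N-x_{k+j}$. The ordering of $x$ gives
\[
u_i+u_j'\le N\qquad\text{for all }i,j.
\]
We have $\Delta(z)=\pm\Delta(s)\Delta(s')\prod_{i,j}(s_i+s_j')$. We separate variables by writing
\[
\pm H_0(\mu)\prod_{i,j}(s_i+s'_j)\prod_i\Phi(s_i)\Phi(s_i')X(-s'_i,\mu)=\iint H_{y,y'}(\mu)\,e^{y\cdot s+y'\cdot s'}dy\,dy'.
\]
By a contour shift, $e^{c_0(\|y\|_1+\|y'\|_1)}H_{y,y'}$ is a multiplier, uniformly in $y$ and $y'$. Applying \eqref{eq:FE} to the last $k$ factors of $M$, we obtain
\[
M^\sharp(x)=\iint\E_q\bigl[H_{y,y'}S_{u+y}\ol{S_{u'+y'}}\bigr]dy\,dy'.
\]
In $M_{J_0}^\sharp$ we move to $\Re s_i=\Re s'_j=c_0/2$. There the orthogonality of the characters of $\mathrm U(n)$ gives
\[
Z(s,-s')=\sum_{\len\lambda\le n}s_\lambda(\Pi_s)\ol{s_\lambda(\Pi_{\bar s'})}\,|\lambda|^{-1}.
\]
Hence
\[
M^\sharp_{J_0}(x)=\iint\IP{a_{u+y},a_{u'+y'}}\Bigl(\int H_{y,y'}\,dm_h\Bigr)dy\,dy'.
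\]
For $\|y\|_1+\|y'\|_1\le\eta\log q$, Proposition \ref{prop:main} shows that the two integrands differ by $O(q^{-\delta}e^{-c_0(\|y\|_1+\|y'\|_1)})$. The remaining $y,y'$ contribute $O(q^{-c_0\eta+\epsilon})$ to each integral, by \eqref{eq:trivial} and the bound $\|a_u\|\ll e^{\epsilon\|u\|_1}$. This proves \eqref{eq:claim}.

Interpolating between \eqref{eq:tails} and \eqref{eq:claim}, we find a $\delta'>0$ such that $\mathcal E^\sharp(x)\ll q^{-\delta/2}e^{-2\delta'\|x\|_1}$. By Fourier inversion,
\[
\mathcal E(z)\Delta(z)\prod_i\Phi(z_i)^2\ll q^{-\delta/2}\qquad\text{for }|\Re z_i|\le\delta'.
\]
The function $\mathcal E\Delta$ is holomorphic and antisymmetric, so $\mathcal E$ is holomorphic. Take a small polydisc about $0$ whose $2k$ radii are distinct. On its distinguished boundary we have $|\Delta(z)\prod_i\Phi(z_i)^2|\gg1$. By the maximum principle, $\mathcal E(z)\ll q^{-\delta/2}$ throughout the polydisc. After decreasing $\delta$, this proves Theorem \ref{thm:B}.\qed

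\begin{thebibliography}{CFKRS}

\bibitem[Ba]{Ba} E.~M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).

\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

\bibitem[BTZ]{BTZ} F. Brumley, J. Thorner and A. Zaman, \emph{Zeros of Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. 24 (2022).

\bibitem[BG]{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. 265 (2006).

\bibitem[CL1]{CL1} V. Chandee and X. Li, \emph{The sixth moment of automorphic $L$-functions}, Algebra Number Theory 11 (2017); arXiv:1708.08406.

\bibitem[CL2]{CL2} V. Chandee and X. Li, \emph{The eighth moment of the family of $\Gamma_1(q)$-automorphic $L$-functions}, arXiv:1708.08410.

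\bibitem[CLMR]{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The eighth moment of Dirichlet $L$-functions II}, Duke Math. J. 173 (2024).

\bibitem[CFKRS]{CFKRS} J.~B. Conrey, D.~W. Farmer, J.~P. Keating, M.~O. Rubinstein and N.~C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem[CIS]{CIS} J.~B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. 22 (2012).

\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003).

\bibitem[DJN]{DJN} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.

\bibitem[FLO]{FLO} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

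\bibitem[HB]{HB} D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).

\bibitem[He]{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[HT]{HT} P. Humphries and J. Thorner, \emph{Zeros of Rankin--Selberg $L$-functions in families}, Compos. Math. 160 (2024); arXiv:2103.05634.

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).

\bibitem[Ja]{Ja} S. Jana, \emph{The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma 10 (2022); arXiv:2012.07817.

\bibitem[JNe]{JNe} S. Jana and P.~D. Nelson, \emph{Analytic newvectors for $\GL_n(\R)$}, arXiv:1911.01880.

\bibitem[JN1]{JN1} S. Jana and R. Nunes, \emph{Spectral reciprocity for $\GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.

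\bibitem[JN2]{JN2} S. Jana and R. Nunes, \emph{Moments of $L$-functions via a relative trace formula}, arXiv:2309.06461.

\bibitem[KS]{KS} J.~P. Keating and N.~C. Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. 214 (2000).

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66 (1999).

\bibitem[Mi]{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).

\bibitem[MS]{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).

\bibitem[Ne]{Ne} P.~D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

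\bibitem[NT]{NT} J. Newton and J.~A. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).

\bibitem[Sh]{Sh} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).

\bibitem[Wa]{Wa} N.~R. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[Ya]{Ya} L. Yang, \emph{Relative trace formula and $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2303.02225.

\end{thebibliography}

\end{document}
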